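\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\Var}{Var}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\up}{{\uparrow}}

\title{On the unimodality of chain polynomials\\ of distributive lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Neggers unimodality conjecture: for every finite poset, the numbers of order-preserving surjections onto chains of size $1,2,3,\ldots$ form a unimodal sequence. Equivalently, the order complex of the proper part of every finite distributive lattice has a unimodal $f$-vector. These are the Cohen--Macaulay complexes attached to the Hopf monoids of posets, acyclic mixed graphs and double posets. We also show that the sequence is strictly log-concave from its peak onward. The main step is a variance bound for the number of ascents of a weighted random linear extension, which we obtain from correlation inequalities.
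\end{abstract}

\section{Introduction}

Let $p(k)$ be a polynomial that counts the admissible colorings of some finite structure with $k$ colors, and write
\[p(k)=\sum_{j} e_j\binom{k}{j}.\]
Then $e_j$ counts the colorings that use each of $j$ given colors. When is the sequence $(e_j)$ unimodal?

The basic example is the order polynomial $\Omega(P,k)$ of a poset $P$ with $n$ elements. Here $e_j=e_j(P)$ is the number of order-preserving surjections $P\to[j]$. It is also the number of chains of length $j$ from the bottom to the top of the distributive lattice of order ideals of $P$.

In 1978 Neggers \cite{neggers} conjectured that $\sum_j e_jx^j$ has only real zeros, and so has unimodal coefficients. Br\"and\'en \cite{branden} disproved Stanley's extension of the real-rootedness conjecture to labeled posets, and Stembridge \cite{stembridge} disproved the original one. The unimodality conjecture remained open. Wagner \cite{wagner} proved real-rootedness for series-parallel posets. The related descent polynomial is unimodal for graded posets \cite{reiner-welker} and log-concave in width two \cite{alexandersson-jal}. For arbitrary posets, the best result we know is that of Bj\"orner and Farley \cite{bjorner-farley}: the first half of $(e_j)$ increases and the last quarter decreases, which gives 75\% of the conjectured inequalities.

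White \cite{white} attaches a simplicial complex $\Sigma(\mathbf h)$ to each structure $\mathbf h$ in a linearized Hopf monoid, and uses the Cohen--Macaulay property to constrain polynomial invariants of $\mathbf h$. For a poset, $(e_j)$ is the $f$-vector of this complex. Nonnegativity of its $h$-vector accounts for the increasing first half. We prove the whole conjecture.

\begin{theorem}\label{thm:main}
Let $P$ be a poset with $n\ge1$ elements. There is an index $m$ such that
\[e_1<e_2<\cdots<e_{m-1}\le e_m>e_{m+1}>\cdots>e_n.\]
Moreover, $e_j^2>e_{j-1}e_{j+1}$ whenever $j\ge m$ and $1<j<n$.
\end{theorem}

The position of the peak depends on $P$. We make no attempt to locate it, and rule out valleys by a second moment estimate. Label $P$ naturally. For $s>0$, choose a linear extension $\sigma$ with probability proportional to $s^{\asc(\sigma)}$, where $\asc$ counts ascents, and write $\EE_s$ and $\Var_s$ for the mean and variance.

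\begin{theorem}\label{thm:var}
For every nonempty finite poset and every $s\in[1,4]$, we have $\Var_s(\asc)\le \EE_s(\asc)$.
\end{theorem}

Real-rootedness would have made $\asc$ a sum of independent Bernoulli variables, for which this bound is immediate. Theorem~\ref{thm:var} says that this consequence survives the counterexamples.

Apart from basic facts on order polynomials, we use only the FKG and Ahlswede--Daykin inequalities. Applying them to weights on the lattice of ideals goes back to Fishburn \cite{fishburn}. Virtanen \cite{virtanen} recently used Fishburn's inequality to couple prefixes of linear extensions, and thereby strengthened Stanley's log-concavity inequality. Our induction evaluates the first two steps of a random flag in two different orders, an idea that also appears in the combinatorial atlas of Chan and Pak \cite{chan-pak}.

Section~\ref{sec:posets} recalls the Hopf monoid of posets and the formulas we need. Section~\ref{sec:flags} states a monotonicity theorem for random flags of ideals and derives Theorem~\ref{thm:var} from it. Section~\ref{sec:chains} deduces Theorem~\ref{thm:main}. The monotonicity theorem is proved in Section~\ref{sec:proof}.

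\section{The Hopf monoid of posets}\label{sec:posets}

Posets form a linearized Hopf monoid \cite{aguiar-ardila}. The product is disjoint union. The coproduct $\Delta_{S,T}(P)$ is $P|_S\otimes P|_T$ when $S$ is an order ideal, and is $0$ otherwise. Thus $\Sigma(P)$ is the order complex of the nonempty proper ideals of $P$. A surjection $f:P\to[j]$ that preserves order corresponds to the flag $f^{-1}([1])\subset\cdots\subset f^{-1}([j-1])$, so $e_j$ counts the faces with $j-1$ vertices. The complex of an acyclic mixed graph or a double poset is $\Sigma(P)$ for an underlying poset $P$ \cite{white}. Hence Theorem~\ref{thm:main} applies to $\Sigma(\mathbf h)$ in those two Hopf monoids as well.

Let $W_P(t)=\sum_\sigma t^{\des(\sigma)}$, summed over the linear extensions of $P$, with $W_\emptyset=1$. Let $h_a$ be the number of linear extensions with $a$ ascents. The theory of $P$-partitions \cite[Section~3.15]{stanley} gives
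\begin{equation}\label{eq:classical}
\sum_{k\ge0}\Omega(P,k+1)\,t^k=\frac{W_P(t)}{(1-t)^{n+1}},
\qquad e_{n-i}=\sum_a h_a\binom ai .
\end{equation}
For example, the zigzag $p_1<p_2>p_3<p_4$ has $(h_1,h_2,h_3)=(1,3,1)$ and $(e_1,\ldots,e_4)=(1,6,10,5)$.

It is convenient to let flags continue forever. Let $\hP$ be obtained by placing an infinite chain $\mathbb N$ above $P$. Every ideal of $\hP$ other than $\hP$ itself is finite, and is comparable with $P$. From now on $I,J,K$ denote finite ideals of $\hP$, and $B,D,E$ denote arbitrary ideals. We write $[I,E]$ for the set of finite ideals between $I$ and $E$, and $(I,E]$ for $[I,E]\setminus\{I\}$. An element $y$ is \emph{available} at $I$ if it is minimal in $\hP\setminus I$, and then $I+y$ denotes the ideal $I\cup\{y\}$.

We call $E$ \emph{saturated} over $I$ if $E=\hP\setminus\up S$ for a set $S$ of elements available at $I$, where $\up S$ is the filter generated by $S$. The extreme cases are $E=\hP$ and $E=I$. If $E$ is saturated over $I$, then it is saturated over every $J\in[I,E]$.

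Suppose that $B\subseteq E$ are both saturated over $I$. List the available elements in $E\setminus B$ in any order $y_1,\ldots,y_r$, and put $E_1=E$ and $E_{k+1}=E_k\setminus\up y_k$. These ideals are saturated over $I$, and $E_{r+1}=B$. Sorting ideals by the first $y_k$ that they contain gives
\begin{equation}\label{eq:split}
[I,E]=[I,B]\ \sqcup\ \bigsqcup_{k=1}^r\,[I+y_k,E_k].
\end{equation}
We will use this decomposition repeatedly, each time with a different order.

\section{Random flags of ideals}\label{sec:flags}

Fix $t\in[1/4,1)$. Put $x=t/(1-t)$ and $\vartheta=x\frac{d}{dx}=t(1-t)\frac{d}{dt}$. Define
\[Z_I=(1-t)^{|I|-n-1}\,W_{P\setminus I}(t),\qquad
Z[I,E]=\sum_{J\in[I,E]}Z_J,\qquad \ell(I,E)=\frac{Z[I,E]}{Z_I}.\]
The weights $Z_J$ decay geometrically along the added chain, and all functions summed against them below grow at most polynomially. So we may differentiate term by term, and pass from finite to infinite intervals by truncation.

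We claim that $\ell(I,\hP)=1/t$, or equivalently that
\begin{equation}\label{eq:eigen}
Z_I=x\sum_{J\in(I,\hP]}Z_J .
\end{equation}
For $I\supseteq P$ this is a geometric series. For $I\subseteq P$, removing the preimage of $1$ from an order-preserving map shows that $Z_I=1+tZ[I,P]$, by \eqref{eq:classical}. Since $\sum_{J\supsetneq P}Z_J=1/t$, the claim follows. Thus the numbers $xZ_J/Z_I$ are the transition probabilities of a random flag.

Now put
\[u_I=\vartheta\log Z_I,\qquad Y_I(J)=1+u_J-u_I,\qquad G(I,E)=\sum_{J\in(I,E]}Z_J\,Y_I(J).\]
Applying $\vartheta$ to \eqref{eq:eigen} gives $G(I,\hP)=0$.

\begin{theorem}\label{thm:mono}
If $E$ is saturated over $I$, then $G(I,E)\ge0$.
\end{theorem}

For $I=\emptyset$ this has a direct meaning. Choose an order-preserving surjection $f:P\to[j]$, with $j$ free, with probability proportional to $x^j$. Let $S$ be a set of minimal elements. Then the probability that $f^{-1}(1)$ avoids $S$ is weakly increasing in $x$ for $x\ge1/3$.

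\begin{lemma}\label{lem:step}
Let $y$ be available at $I$. If Theorem~\ref{thm:mono} holds at $I$ and at all larger ideals, then $t\le u_I-u_{I+y}\le1$.
\end{lemma}

\begin{proof}
Since $G(I,\hP)=G(I+y,\hP)=0$, we have
\[0\ge -G(I,\hP\setminus\up y)=\sum_{J\in[I+y,\hP]}Z_JY_I(J)=Z_{I+y}\Bigl(1-\frac{u_I-u_{I+y}}{t}\Bigr).\]
This is the lower bound. It also holds at larger ideals, so $Y_I$ is decreasing. Let $E$ be the saturated ideal whose only available element is $y$. Then $(I,E]=[I+y,E]$, and $G(I,E)\ge0$ forces $Y_I(I+y)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
By continuity we may assume that $s>1$, and we take $t=1/s$. Put
\[v_I=\vartheta u_I+u_I+|I|-n-1+2(1-t)^2.\]
For $I\subsetneq P$, compute moments in the poset $P\setminus I$. Then
\[u_I=(1-t)\,\EE_s(\des)+t\,(|P\setminus I|+1),\qquad
v_I=(1-t)^2\bigl(\Var_s(\asc)-\EE_s(\asc)\bigr).\]
So we must show that $v_I\le0$ for $I\subsetneq P$. Define
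\[Q(I,E)=\sum_{J\in(I,E]}Z_J\bigl(Y_I(J)^2-|J\setminus I|+1\bigr),\qquad C=\sum_{J\supseteq P}Z_Jv_J.\]
Applying $\vartheta$ to $G(I,\hP)=0$ gives $\sum_{J\supsetneq I}Z_J\bigl(Y_I(J)^2+\vartheta u_J-\vartheta u_I\bigr)=0$. Hence $\sum_{J\supsetneq I}Z_J(v_I-v_J)=Q(I,\hP)$, that is,
\begin{equation}\label{eq:v}
x^{-1}Z_Iv_I=\sum_{I\subsetneq J\subsetneq P}Z_Jv_J+C+Q(I,\hP).
\end{equation}
We will prove that, for $I\subsetneq P$ and $E$ saturated over $I$,
\begin{equation}\label{eq:Q}
Q(I,E)\le G(I,E)-C\cdot\mathbf 1_{E=\hP}.
\end{equation}
Then $C+Q(I,\hP)\le0$, and \eqref{eq:v} gives $v_I\le0$ by induction on $|P\setminus I|$.

If $|P\setminus I|=1$, then $E$ is $I$ or $\hP$, and \eqref{eq:Q} follows from \eqref{eq:v} because $v_I=0$. Otherwise we use induction, and apply \eqref{eq:split} with $B=I$. Order the $y_k$ so that the numbers $\delta_k=Y_I(I+y_k)$ weakly decrease. They lie in $[0,1]$ by Lemma~\ref{lem:step}. Write $I_k=I+y_k$, and let $b_k$ be the sum of $Z_JY_I(J)$ over $[I_k,E_k]$. Since $Y_I=Y_{I_k}-1+\delta_k$, the contribution of $[I_k,E_k]$ to $Q(I,E)$ equals
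\[\delta_kb_k+Q(I_k,E_k)-(2-\delta_k)\,G(I_k,E_k)-\delta_k\sum_{J\in(I_k,E_k]}Z_J .\]
By induction and Theorem~\ref{thm:mono}, this is at most $\delta_kb_k-C\cdot\mathbf 1_{E_k=\hP}$. We have $E_k=\hP$ exactly when $k=1$ and $E=\hP$. Finally,
\[b_1+\cdots+b_k=G(I,E)-G(I,E_{k+1})\le G(I,E),\]
so summation by parts gives $\sum_k\delta_kb_k\le G(I,E)$.
\end{proof}

\section{Application to chain polynomials}\label{sec:chains}

Put $g_i=e_{n-i}$ for $0\le i\le n-1$. These numbers are positive. Put $\mu(s)=\EE_s(\asc)$, which is weakly increasing in $s$. Exchanging the two entries of a descent produces a linear extension with an ascent in that position. Therefore $\mu(s)\ge\mu(1)\ge(n-1)/2$ for $s\ge1$.

\begin{lemma}\label{lem:valley}
Let $z\ge1$ and $1\le i\le n-2$. If $g_i\le zg_{i-1}$, then $g_{i+1}<zg_i$.
\end{lemma}

\begin{proof}
Suppose that $g_i\le zg_{i-1}$ and $g_{i+1}\ge zg_i$. By \eqref{eq:classical} we have $(i+1)g_{i+1}\le(n-1-i)g_i$. Hence $n\ge2i+2$, and $\mu(s)>i$ for all $s\ge1$.

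Put $N=z(i+1)$. For $\kappa\ge0$ define a monic quadratic in $a$ by
\[R_\kappa(a)=c(c-1-N)+\kappa(zi-c),\qquad\text{where } c=a-i+1.\]
Since $\binom ai=\frac ci\binom a{i-1}$ and $\binom a{i+1}=\frac{c(c-1)}{i(i+1)}\binom a{i-1}$, our two assumptions give
\begin{equation}\label{eq:R}
\sum_ah_a\binom a{i-1}R_\kappa(a)\ge0.
\end{equation}
With $d=(1+N+\kappa)/2-zi$, the roots of $R_\kappa$ are $a_\pm=a_0\pm\rho$, where
\[a_0=d+(z+1)i-1,\qquad \rho^2=d^2+z(z+1)i .\]
In particular $\rho^2>a_0$. Evaluating at $c=0$ and $c=N+1$ shows that $a_-\ge i-1$ and $a_+\ge i+N\ge2i+1$.

Interpolate $\log\binom a{i-1}$ linearly between the integers $a\ge i-1$. The result is concave and weakly increasing. Let $\gamma+a\log s$ be its chord between $a_-$ and $a_+$. Then $s=s(\kappa)$ is continuous in $\kappa$, and concavity gives
\[1\le s\le\binom{2i+1}{i-1}^{1/(i+2)}<4.\]
We have $\binom a{i-1}\ge e^\gamma s^a$ at the integers where $R_\kappa(a)<0$, and the reverse inequality at all other integers $a\ge0$. So \eqref{eq:R} implies $\EE_s(R_\kappa(\asc))\ge0$. By Theorem~\ref{thm:var}, the number $\mu=\mu(s(\kappa))$ satisfies
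\begin{equation}\label{eq:contra}
(\mu-a_-)(a_+-\mu)\le\Var_s(\asc)\le\mu\qquad\text{for every }\kappa\ge0.
\end{equation}

Equality $\mu=a_0$ is impossible, because $\rho^2>a_0$. As $\kappa\to\infty$, we have $a_0\to\infty$ while $\mu\le n-1$. By continuity, $\mu<a_0$ at $\kappa=0$. There $a_-=i-1$ and $a_+=i+N$, so $b=\mu-i$ satisfies $0<b<(N-1)/2$. Now \eqref{eq:contra} reads
\[(N-i)+b(N-2-b)\le0.\]
But $N-i\ge1$. The second term is nonnegative if $N\ge3$, and is at least $-b^2>-1$ if $2\le N<3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $z=1$ in Lemma~\ref{lem:valley}. As soon as $g_i\le g_{i-1}$, we get $g_i>g_{i+1}>\cdots>g_{n-1}$. This is the first assertion. If $j\ge m$ and $1<j<n$, take $i=n-j$ and $z=g_i/g_{i-1}>1$. The lemma gives $g_{i-1}g_{i+1}<g_i^2$.
\end{proof}

\section{Proof of the monotonicity theorem}\label{sec:proof}

A positive weight $\nu$ on a finite distributive lattice is \emph{log-supermodular} if $\nu(a)\nu(b)\le\nu(a\vee b)\nu(a\wedge b)$. For such a weight, the Ahlswede--Daykin inequality \cite{ahlswede-daykin} states that
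\[\nu(\mathcal A)\nu(\mathcal B)\le\nu(\mathcal A\vee\mathcal B)\nu(\mathcal A\wedge\mathcal B)\]
for all subsets $\mathcal A,\mathcal B$, with joins and meets taken elementwise. The FKG inequality \cite{fkg} states that two decreasing functions have nonnegative covariance. Throughout, monotonicity of functions is meant in the weak sense. Conditioning on monotone events gives the following consequence.

\begin{quote}
(M) The $\nu$-average of a decreasing function over $[I,E]$ decreases when $I$ or $E$ is enlarged.
\end{quote}

We write $\EE_{[I,E]}$ for the average over $[I,E]$ with weights $Z_J$.

\begin{lemma}\label{lem:corr}
Let $I\subseteq D\subseteq E$ be ideals, and let $y$ be available at $I$.
\begin{enumerate}
\item[(a)] The weight $J\mapsto Z_J$ is log-supermodular. So is $J\mapsto Z[J,E]$, for $J\subseteq E$.
\item[(b)] The function $J\mapsto\ell(J,E)$ is decreasing, for $J\subseteq E$.
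\item[(c)] If $y\notin D$, then $\ell(I+y,D+y)\ge\ell(I,D)$.
\item[(d)] If $y\in D$, then
\[\ell(I,E)-\ell(I+y,E)\le1\quad\text{and}\quad \EE_{[I,D]}\,\ell(\cdot,E)-\EE_{[I+y,D]}\,\ell(\cdot,E)\le1.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Incomparable ideals are contained in $P$. Let $\hat1$ be the least element of the added chain. For $J\subseteq P$, equation \eqref{eq:classical} gives $Z_J=\sum_ft^{f(\hat1)}$, over the order-preserving maps $f:P\cup\{\hat1\}\to\{-1,0,1,\ldots\}$ with $f^{-1}(-1)=J$. Pointwise minimum and maximum of such maps give the union and intersection of the ideals. So the Ahlswede--Daykin inequality gives the first claim. Applying it to $[J,E]$ and $[J',E]$ gives the second.

(b) The number $t\,\ell(J,E)$ is the average of $\mathbf 1_{K\subseteq E}$ over $K\in[J,\hP]$, so (M) applies.

(c) By (a), $Z_{J+y}/Z_{I+y}\ge Z_J/Z_I$ for each $J\in[I,D]$.

(d) For $K\supseteq I+y$, put $R(K)=Z_{K\setminus\{y\}}/Z_K$ if $K\setminus\{y\}$ is an ideal, and $R(K)=0$ otherwise. By (a), $R$ is decreasing. We consider two experiments, in which ideals are chosen with weights $Z$.

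In the first, choose $K\in[I,\hP]$, and let $A$ be the event $y\in K$. In the second, choose $J\in[I,D]$ and then $K\in[J,\hP]$, and let $A$ be the event $y\in J$. By \eqref{eq:eigen}, the pair $(J,K)$ has probability proportional to $Z_K$. In each experiment put
\[q=\Pr(A),\qquad \pi=\Pr(K\subseteq E),\qquad \pi'=\Pr(K\subseteq E\mid A).\]
The two differences in (d) are the two values of $(\pi-\pi')/t$. We claim that in both cases
\begin{equation}\label{eq:notA}
\Pr(K\subseteq E\text{ and not }A)\le\pi'.
\end{equation}

In the first experiment, the left side is $q\pi'\,\EE_{[I+y,E]}R$, and $R\le R(I+y)=1/q$. In the second, $1/q=\EE_{[I+y,D]}(1+R)$. Adjoining $y$ to both $J$ and $K$ shows that the left side is at most
\[q\pi'\,\EE\bigl(1+R(K)\mid A,\ K\subseteq E\bigr).\]
Given $J\ni y$, we have $\EE_{[J,E]}(1+R)\le\EE_{[I+y,D]}(1+R)$ by (M). This proves \eqref{eq:notA}.

Thus $\pi-\pi'\le q\pi'$. Also $1-\pi\ge q(1-\pi')$, so $\pi-\pi'\le(1-q)(1-\pi')$. The product of the two bounds is at most $1/16$. Hence $\pi-\pi'\le1/4\le t$.
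\end{proof}

The next lemma replaces a decreasing function by a positive combination of saturated ideals.

\begin{lemma}\label{lem:greedy}
Let $D\ne I$ be saturated over $I$, and let $\nu$ be log-supermodular on $[I,D]$. Let $Y$ and $\varphi\ge0$ be decreasing on $(I,D]$. One can order the available elements of $D$ as $y_1,\ldots,y_r$ so that the following holds. Put $D_1=D$ and $D_{k+1}=D_k\setminus\up y_k$, let $p_k$ be the $\nu$-average of $\varphi$ over $[I+y_k,D_k]$, and let $p_0=0$. Then $p_0\le p_1\le\cdots\le p_r$, and
\[\sum_{J\in(I,D]}\nu(J)Y(J)\varphi(J)\ \ge\ \sum_{k=1}^r(p_k-p_{k-1})\sum_{J\in(I,D_k]}\nu(J)Y(J).\]
\end{lemma}

\begin{proof}
At each step choose $y_k\in D_k$ to minimize $p_k$. By (M), $p_{k+1}$ is at least the average of $\varphi$ over $[I+y_{k+1},D_k]$, which is at least $p_k$. On $[I+y_k,D_k]$, the FKG inequality gives $\sum\nu Y\varphi\ge p_k\sum\nu Y$. Add these inequalities using \eqref{eq:split}, and sum by parts.
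\end{proof}

We prove Theorem~\ref{thm:mono} together with an inequality about two consecutive steps of a flag. For $I\subseteq D\subseteq E$ and real $c$, define
\[\beta(I,E;c)=\sum_{K\in[I,E]}Z_K(u_K-c),\qquad \alpha(I,D,E;c)=\sum_{J\in(I,D]}\beta(J,E;c-1).\]
Directly from the definitions,
\begin{align}
\beta(I,E;u_I-1+\tau)&=Z_I\bigl(1-\tau\,\ell(I,E)\bigr)+G(I,E),\label{eq:beta}\\
\alpha(I,D,E;c)&=\sum_{J\in(I,D]}\Bigl(Z_J\bigl(1+(u_J-c)\,\ell(J,E)\bigr)+G(J,E)\Bigr).\label{eq:alpha}
\end{align}
Suppose that $D\subseteq B$ in \eqref{eq:split}. Then $J\mapsto J+y_k$ is a bijection from $(I,D]$ to $(I+y_k,D+y_k]$. Splitting the sums over $K$ therefore gives
\begin{equation}\label{eq:pieces}
\alpha(I,D,E;c)=\alpha(I,D,B;c)+\sum_k\alpha_k,\qquad \beta(I,E;c)=\beta(I,B;c)+\sum_k\beta_k,
\end{equation}
where $\alpha_k=\alpha(I+y_k,D+y_k,E_k;c)$ and $\beta_k=\beta(I+y_k,E_k;c)$. We also put
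\[w_k=\ell(I+y_k,D+y_k)-1.\]
This number depends on the element $y_k$ but not on its place in the order, so we may sort by it.

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Put $c_I=u_I-1+t$. We prove the following two statements by induction on $|P\setminus I|$.
\begin{itemize}
\item[$(\mathrm A_I)$] If $E$ is saturated over $I$, then $G(I,E)\ge0$.
\item[$(\mathrm B_I)$] If $E$ is saturated over $I$, if $D$ is any ideal with $I\subseteq D\subseteq E$, and if $c\ge c_I$, then
\[\alpha(I,D,E;c)\ge\bigl(\ell(I,D)-1\bigr)\,\beta(I,E;c).\]
\end{itemize}
In $(\mathrm B_I)$, the difference of the two sides is affine in $c$, with slope
\[\sum_{J\in(I,D]}Z_J\bigl(\ell(I,E)-\ell(J,E)\bigr)\ge0.\]
So it suffices to prove the inequality for one value $c\le c_I$. The case $D=I$ is trivial. We also note that $(\mathrm A_I)$ and \eqref{eq:beta} imply
\begin{equation}\label{eq:betapos}
\beta(I,E;c_I)\ge0.
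\end{equation}

If $I\supseteq P$, the only saturated ideals are $I$ and $\hP$, so $(\mathrm A_I)$ holds. For these $I$, Steps 2 and 3 prove $(\mathrm B_I)$ without using $(\mathrm B_J)$ for any other $J$. If $I\subsetneq P$, we may assume both statements at every larger ideal.

\medskip\noindent\emph{Step 1: proof of $(\mathrm A_I)$.}
Let $D$ minimize $G(I,D)$ among the ideals saturated over $I$, and suppose that $G(I,D)<0$. Then $D\ne I,\hP$. Take $c=u_I-1$, and apply \eqref{eq:pieces} with $B=D$ and $E=\hP$. We estimate $\sum_k\alpha_k$ in two ways.

First, \eqref{eq:alpha} and the statements $(\mathrm A_J)$ give
\[\sum_k\alpha_k\le\frac{G(I,D)}t-\sum_{J\in(I,D]}Z_JY_I(J)\,\ell(J,D).\]
By induction and Lemma~\ref{lem:step}, $Y_I$ is decreasing on $(I,D]$. Apply Lemma~\ref{lem:greedy} with $\varphi=\ell(\cdot,D)$. Since $G(I,D_k)\ge G(I,D)$, the last sum is at least $p_rG(I,D)$. Here $p_r\le\ell(I,D)<1/t$. Hence $\sum_k\alpha_k<0$.

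Second, choose the order in \eqref{eq:pieces} as follows. List first the elements $y$ with $c<c_{I+y}$, and then the others in order of increasing $w_k$. For an element of the first kind, we use that $\alpha$ is decreasing in $c$. Then $(\mathrm B_{I+y_k})$ and \eqref{eq:betapos}, at the value $c_{I+y_k}$, give $\alpha_k\ge0$. For the others, $(\mathrm B_{I+y_k})$ gives $\alpha_k\ge w_k\beta_k$. Every tail sum satisfies
\[\beta_k+\beta_{k+1}+\cdots=G(I,E_k)-G(I,D)\ge0.\]
Summation by parts now gives $\sum_k\alpha_k\ge0$, a contradiction.

From here on Lemma~\ref{lem:step} applies at $I$ as well. We write $Y=Y_I$.

\medskip\noindent\emph{Step 2: proof of $(\mathrm B_I)$ for saturated $D\ne I$.}
Put $w=\ell(I,D)-1$. Let $\tau$ be the largest number in $[0,t]$ such that
\[\Gamma(E')=\sum_{J\in(I,E']}Z_J\bigl(Y(J)-\tau\bigr)\]
is nonnegative for all saturated $E'$ with $D\subseteq E'\subseteq E$. It exists by $(\mathrm A_I)$. Let $B$ minimize $\Gamma$ among these ideals. If $\tau<t$, then $\Gamma(B)=0$.

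Take $c=u_I-1+\tau$, and apply \eqref{eq:pieces} with the $w_k$ in increasing order. By Lemma~\ref{lem:step} we have $c\ge c_{I+y_k}$, so $\alpha_k\ge w_k\beta_k$ by induction. By Lemma~\ref{lem:corr}(c), $w_k\ge w$. The tail sums of the $\beta_k$ are $\Gamma(E_k)-\Gamma(B)\ge0$. Therefore
\[\sum_k(\alpha_k-w\beta_k)\ge\sum_k(w_k-w)\beta_k\ge0.\]
It remains to show that $\alpha(I,D,B;c)\ge w\,\beta(I,B;c)$. Put $\ell_J=\ell(J,B)$. For the rest of this step, sums run over $J\in(I,D]$. We have $\beta(I,B;c)=(1-\tau)Z_I+\Gamma(B)$ and $wZ_I=\sum Z_J$. By \eqref{eq:alpha} and $(\mathrm A_J)$, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum Z_J\bigl(\tau+(Y(J)-\tau)\,\ell_J\bigr)\ge w\,\Gamma(B).
\end{equation}

Suppose first that $\tau<t$, so that the right side is $0$. Apply Lemma~\ref{lem:greedy} with $\varphi(J)=\ell_J$. By $(\mathrm A_I)$ and $\Gamma(D)\ge0$,
\[\sum Z_JY(J)\,\ell_J\ge p_1G(I,D)\ge p_1\tau\sum Z_J .\]
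By parts (d) and (b) of Lemma~\ref{lem:corr},
\[1+p_1\ge\EE_{[I,D]}\,\ell(\cdot,B)\ge\frac{\sum Z_J\ell_J}{\sum Z_J}.\]
Together these give \eqref{eq:goal}.

Now suppose that $\tau=t$. We have $0\le\Gamma(B)\le\Gamma(D)$ and $w\le\ell_I-1$. Put $\delta_J=\ell_I-\ell_J$, a nonnegative increasing function. The left side of \eqref{eq:goal} minus $(\ell_I-1)\Gamma(D)$ equals
\[\sum Z_J\,Y(J)\,(1-\delta_J)_+\ +\ \sum Z_J\bigl(t\delta_J-Y(J)\,(\delta_J-1)_+\bigr),\]
where $(\cdot)_+$ denotes the positive part. The first sum is nonnegative by Lemma~\ref{lem:greedy} and $(\mathrm A_I)$. For the second, Lemma~\ref{lem:corr}(d) gives $\delta_J\le|J\setminus I|$. So Lemma~\ref{lem:step} gives
\[Y(J)\le1-t\,|J\setminus I|\le1-\delta_J/4.\]
If $\delta_J>1$, then
\[Y(J)(\delta_J-1)\le\frac{(4-\delta_J)(\delta_J-1)}4=\frac{\delta_J-(\delta_J-2)^2}4\le t\delta_J .\]
Thus every term of the second sum is nonnegative, and \eqref{eq:goal} holds.

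\medskip\noindent\emph{Step 3: proof of $(\mathrm B_I)$ for arbitrary $D\neq I$.}
Let $\overline D$ be the saturated ideal with the same available elements as $D$. Then $D\subseteq\overline D\subseteq E$. Apply Lemma~\ref{lem:greedy} to $\overline D$, with weight $\nu(J)=Z[J,E]$, with $\varphi(J)=\mathbf 1_{J\subseteq D}$, and with $\beta(J,E;c_I-1)/Z[J,E]$ in the role of $Y$. This last function is decreasing by (M). Together with Step 2, the lemma gives
\[\alpha(I,D,E;c_I)\ge\sum_k(p_k-p_{k-1})\,\alpha(I,D_k,E;c_I)\ge\widetilde w\,\beta(I,E;c_I),\]
where
\[\widetilde w=\sum_k(p_k-p_{k-1})\bigl(\ell(I,D_k)-1\bigr)=\frac1{Z_I}\sum_kp_k\,Z[I+y_k,D_k].\]
Both $\varphi$ and $\nu(J)/Z_J=\ell(J,E)$ are decreasing. So the FKG inequality gives $p_k\ge\EE_{[I+y_k,D_k]}\varphi$. Hence $\widetilde w\ge\ell(I,D)-1$, and \eqref{eq:betapos} completes the proof.
\end{proof}

\section{Future Work}

The argument leaves several questions unanswered.
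\begin{enumerate}
\item Do Theorems~\ref{thm:var} and~\ref{thm:mono} hold for all $s\ge1$ and all $t\in(0,1)$? We needed $t\ge1/4$ only in Lemma~\ref{lem:corr}(d) and Step 2.
\item Is $(e_j)$ also log-concave before its peak? This would follow from log-concavity of the coefficients of $W_P$. Our results do not settle even their unimodality.
\item Does Theorem~\ref{thm:main} have an analogue for labeled posets, or for the relative complexes that White attaches to double posets? The bound $\mu(s)\ge(n-1)/2$ in Section~\ref{sec:chains} uses the natural labeling.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{aguiar-ardila} M. Aguiar and F. Ardila, \emph{Hopf monoids and generalized permutahedra}, Mem. Amer. Math. Soc. \textbf{289} (2023).

\bibitem{ahlswede-daykin} R. Ahlswede and D. E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 183--185.

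\bibitem{alexandersson-jal} P. Alexandersson and A. Jal, \emph{Rook matroids and log-concavity of $P$-Eulerian polynomials}, arXiv:2410.00127.

\bibitem{bjorner-farley} A. Bj\"orner and J. D. Farley, \emph{Chain polynomials of distributive lattices are 75\% unimodal}, Electron. J. Combin. \textbf{12} (2005).

\bibitem{branden} P. Br\"and\'en, \emph{Counterexamples to the Neggers--Stanley conjecture}, Electron. Res. Announc. Amer. Math. Soc. \textbf{10} (2004), 155--158.

\bibitem{chan-pak} S. H. Chan and I. Pak, \emph{Log-concave poset inequalities}, J. Assoc. Math. Res. \textbf{2} (2024), 53--153.

\bibitem{fishburn} P. C. Fishburn, \emph{A correlational inequality for linear extensions of a poset}, Order \textbf{1} (1984), 127--137.

\bibitem{fkg} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. \textbf{22} (1971), 89--103.

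\bibitem{neggers} J. Neggers, \emph{Representations of finite partially ordered sets}, J. Combin. Inform. System Sci. \textbf{3} (1978), 113--133.

\bibitem{reiner-welker} V. Reiner and V. Welker, \emph{On the Charney--Davis and Neggers--Stanley conjectures}, J. Combin. Theory Ser. A \textbf{109} (2005), 247--280.

\bibitem{stanley} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol. 1, 2nd ed., Cambridge University Press, 2012.

\bibitem{stembridge} J. R. Stembridge, \emph{Counterexamples to the poset conjectures of Neggers, Stanley, and Stembridge}, Trans. Amer. Math. Soc. \textbf{359} (2007), 1115--1128.

\bibitem{virtanen} J. T. Virtanen, \emph{An inclusion coupling of prefix laws and the Chan--Pak rank inequality for all finite posets}, arXiv:2610.25227.

\bibitem{wagner} D. G. Wagner, \emph{Enumeration of functions from posets to chains}, European J. Combin. \textbf{13} (1992), 313--324.

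\bibitem{white} J. A. White, \emph{On Cohen--Macaulay Hopf monoids in species}, arXiv:2006.16348.

\end{thebibliography}

\end{document}
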